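\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\He}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\DH}{\Delta_{\mathscr H}}
\newcommand{\nH}{\nabla_{\mathscr H}}
\newcommand{\cN}{\mathscr N}
\newcommand{\cF}{\mathscr F}
\newcommand{\cP}{\mathscr P}
\newcommand{\cM}{\mathscr M}
\newcommand{\cO}{\mathscr O}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cY}{\mathscr Y}

\title[Gevrey regularity of free boundaries in Carnot groups]{Optimal Gevrey regularity of the free boundary for the obstacle problem in Carnot groups}
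\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a Carnot group of step $r$ the free boundary of the obstacle problem is, near each regular point, a hypersurface of Gevrey class $r$. This index is optimal in every group of step two, in particular in the Heisenberg groups, and in some group of each step. As a consequence, the analyticity theorem of Kinderlehrer and Nirenberg holds in a Carnot group if and only if the group is Abelian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two theorems from 1977 describe the regular part of the free boundary in the classical obstacle problem. Caffarelli \cite{Ca77} proved that it is a continuously differentiable hypersurface, and Kinderlehrer and Nirenberg \cite{KN77} proved that such a hypersurface is then real-analytic. This paper is about the counterpart of the second theorem for the problem
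\begin{equation}\label{op}
\DH u=\chi_{\{u>0\}},\qquad u\ge 0,
\end{equation}
where $\DH$ is a horizontal Laplacean in a Carnot group $\G$. We write $\Om(u)=\{u>0\}$, and $\cF(u)=\pa\Om(u)$ for the free boundary.

The optimal regularity of $u$ was found by Danielli, Garofalo and Salsa \cite{DGS}, see also \cite{MM}. Danielli, Garofalo and Petrosyan \cite{DGP} then obtained the analogue of Caffarelli's theorem in groups of step two: where $\{u=0\}$ is sufficiently thick, $\Om(u)$ is bounded by a non-characteristic $C^{1,\alpha}$ hypersurface. For the size of $\cF(u)$ in arbitrary step see \cite{BG}. With the application to \eqref{op} in mind, Banerjee, Garofalo and Munive \cite{BGM1} proved Schauder estimates at non-characteristic $C^{1,\alpha}$ boundaries. They asked whether the higher regularity theory of \cite{KN77}, and that of De Silva and Savin \cite{DS}, can be carried over to Carnot groups. The linear Schauder theory at smooth non-characteristic boundaries, which starts with Jerison \cite{Je}, has been developed in \cite{BCC,BGM2}.

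It is not clear at the outset what the final answer should be. In the Heisenberg groups $\DH$ is analytic hypoelliptic \cite{Ta,Tr}. There $u$ is analytic in $\Om(u)$, and one might expect the free boundary to be analytic as well. In other groups analytic hypoellipticity can fail \cite{BaGo,He,Ch}, and the general interior result is the theorem of Derridj and Zuily \cite{DZ}, which gives the Gevrey class $G^r$ in step $r$. Recall that $G^\sigma$ is defined by the local bounds $|\pa^\gamma g|\le C^{|\gamma|+1}(|\gamma|!)^\sigma$, so that $G^1$ consists of the analytic functions.

\begin{definition}\label{D:reg}
A point $p_0\in\cF(u)$ is \emph{regular} if, along some sequence $t\to0$, the functions $t^{-2}u(p_0\,\delta_tp)$ converge locally uniformly to $\frac12\ell(p)_+^2$, where $\ell$ is a unit linear function of the horizontal coordinates.
\end{definition}

Every point near which $\Om(u)$ is bounded by a non-characteristic $C^1$ hypersurface is regular, see Lemma \ref{L:reg}. This covers the points treated in \cite{DGP}. Our main results are the following two theorems.

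\begin{theorem}\label{main}
Let $\G$ be a Carnot group of step $r\ge2$, let $u$ solve \eqref{op} in an open subset of $\G$, and let $p_0\in\cF(u)$ be regular. Then, near $p_0$, the free boundary is a non-characteristic hypersurface of class $G^r$. Moreover, the restriction of $\sqrt u$ to $\Om(u)$ is of class $G^r$ up to this hypersurface.
\end{theorem}

\begin{theorem}\label{sharp}
\begin{itemize}
\item[(i)] In every non-Abelian Carnot group, and for every horizontal Laplacean, there is a solution of \eqref{op} with a regular point near which the free boundary is not of class $G^\sigma$ for any $\sigma<2$.
\item[(ii)] For every $r\ge2$ there are a Carnot group of step $r$ and a solution of \eqref{op} with a regular point near which the free boundary is not of class $G^\sigma$ for any $\sigma<r$.
\end{itemize}
\end{theorem}

\begin{corollary}
In each Carnot group of step two the free boundaries of \cite{DGP} are of class $G^2$, and the index $2$ cannot be lowered. Regular free boundaries in $\G$ are always real-analytic if and only if $\G$ is Abelian.
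\end{corollary}

In the Heisenberg groups the loss of analyticity is purely a boundary effect. For an individual group of step $r\ge3$ the two theorems place the optimal index in $[2,r]$, and we do not determine it. We also do not address the classification of blow-ups in step $r\ge 3$.

The proof of Theorem \ref{main} works with $D=\sqrt{2u}$. As a preliminary step we show by compactness that $D$ is smooth up to a flat free boundary. This step follows the polynomial approximation scheme of Caffarelli \cite{Ca89} and the improvement of flatness of De Silva \cite{DeS}; see also \cite{LZ} for the Euclidean obstacle problem. We then apply the hodograph transformation of \cite{KN77}, but to $D$ rather than to a derivative of $u$. The resulting equation degenerates at the boundary, and its vector fields depend on the unknown. However, it is in divergence form with a convex Lagrangian, and this permits an induction of the type used by Friedman \cite{Fr} and in \cite{DZ}. A related nonlinear Gevrey estimate, in the interior, is in \cite{CLX}.

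Theorem \ref{sharp}(ii) rests on the separated solutions of Baouendi--Goulaouic \cite{BaGo} and Ole\u{\i}nik \cite{Ol}, used as test functions. Part (i) is harder, since in the Heisenberg groups there are no interior singularities to exploit. The Dirichlet problem in a half-space has non-analytic solutions, which come from the complex zeros of a parabolic cylinder function. This mechanism is familiar from the interior theory \cite{He,PR,Ch}. But it cannot be used perturbatively as it stands, because an arbitrarily small displacement of the boundary changes these solutions completely at high frequency. We show that such solutions exist for \emph{every} nearly flat boundary of class $G^\sigma$, $\sigma<2$, and we then deform the free boundary infinitely many times.

We are not aware of earlier work on the analytic or Gevrey regularity of the free boundary in \eqref{op}. The closest precedent we know is the Gevrey regularity in time for the Stefan problem \cite{KN78}. For recent results on the obstacle problem for the Kolmogorov operator see \cite{Bo,Ny,JKO}.

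Section \ref{S:prel} fixes the notation and lists the known results that we use. Section \ref{S:basic} contains the estimates for flat solutions, and Theorem \ref{main} is proved in Section \ref{S:main}. Section \ref{S:lin} treats the linear Dirichlet problem in the Heisenberg groups, and Theorem \ref{sharp} is proved in Section \ref{S:sharp}.

\section{Preliminaries}\label{S:prel}

\subsection{Carnot groups and adapted coordinates}

We refer to \cite{BLU,F} for the background. Let $\g=\g_1\oplus\dots\oplus\g_r$ be the Lie algebra of $\G$, with $m=\dim\g_1$ and $N=\dim\g$. An orthonormal basis $e_1,\dots,e_m$ of $\g_1$ gives left-invariant vector fields $X_1,\dots,X_m$, and
\[
\nH=(X_1,\dots,X_m),\qquad \DH=\sum_{j=1}^mX_j^2 .
\]
The operator $\DH$ does not depend on the basis, and its null solutions are called harmonic. For a word $I$ of length $|I|$, $X^I$ is the corresponding product of the $X_j$. We denote the identity by $e$, the dilations by $\delta_t$, and the Carnot--Carath\'eodory balls by $B(p,t)$, with $B(t)=B(e,t)$. The horizontal Sobolev spaces are $\mathscr L^{1,2}$ and $\mathscr L^{1,2}_0$.

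A \emph{unit linear function} is $\ell(p)=\langle\xi_1(p),\nu\rangle$, where $\xi_1(p)$ is the component of $\log p$ in $\g_1$ and $\nu\in\g_1$ is a unit vector. It is a $1$-Lipschitz homomorphism into $\R$, with $\nH\ell=\nu$ and $\DH\ell=0$. Choose the basis so that $e_1=\nu$. Every point can be written as $p=w\exp(xe_1)$, with $x=\ell(p)$ and $w\in\ker\ell\cong\R^{N-1}$. In these \emph{adapted coordinates}
\begin{equation}\label{coord}
X_1=\pa_x,\qquad X_j=\sum_{l}b_{jl}(x,w)\,\pa_{w_l}\quad(j\ge2),
\end{equation}
with polynomial $b_{jl}$. More precisely, $X_j=\sum_i\frac{x^i}{i!}(\operatorname{ad}e_1)^ie_j$, the brackets being viewed as left-invariant fields on $\ker\ell$. Hence for $j\ge2$ the field $X_j$ strictly lowers the homogeneous degree in $w$ of a polynomial.

We let $\cP_k$ be the space of polynomials of homogeneous degree at most $k$, and $\cP_k^0$ the subspace of those vanishing at $e$. The norm of a polynomial is $\|P\|=\sup_{B(1)}|P|$.

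\subsection{Gevrey classes}

The class $G^\sigma$ is stable under products, composition, inversion of maps, implicit functions and flows of vector fields \cite{Ko1,Ko2}. For $\sigma>1$ it contains cut-off functions. A compactly supported or periodic function is of class $G^\sigma$ exactly when its Fourier transform is $O(e^{-c|\xi|^{1/\sigma}})$ for some $c>0$, and the constants in the two descriptions control each other \cite{Ro}.

\begin{lemma}\label{L:approx}
Let $\sigma>1$ and let $g$ be smooth in an open set. Suppose that for all small $\ve>0$ there is a function $g_\ve$ with $|g-g_\ve|\le C\ve$ and $|\pa^\gamma g_\ve|\le\ve^{-1}C^{|\gamma|+1}(|\gamma|!)^\sigma$ for all $\gamma$. Then $g\in G^\sigma$.
\end{lemma}

\begin{proof}
If $\chi$ is a cut-off function of class $G^\sigma$, then $|\widehat{\chi g}(\xi)|\le C\ve+C\ve^{-1}e^{-2c|\xi|^{1/\sigma}}$. For large $|\xi|$ choose $\ve=e^{-c|\xi|^{1/\sigma}}$.
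\end{proof}

\subsection{Linear estimates}

We use the following known facts.
\begin{itemize}
\item[(L1)] If $v$ and $\DH v$ are bounded, then $v$ is locally H\"older continuous. If $\DH v$ is smooth, so is $v$. Both statements come with interior estimates. A harmonic function in $\G$ of polynomial growth is a polynomial. See \cite{F,BLU}.
\item[(L2)] A harmonic function of finite energy which vanishes on a smooth non-characteristic portion of the boundary is $C^\infty$ up to that portion, with estimates. See \cite{KoN,De}, and also \cite{BGM2}. For the half-balls $B(1)\cap\{\ell>0\}$ the constants are uniform in $\ell$.
\item[(L3)] For $f\in\mathscr L^{1,2}(\G)$ supported in a fixed compact set,
\[
\|f\|_{H^{1/r}}\le C(\|\nH f\|_{L^2}+\|f\|_{L^2}),
\]
where $H^{1/r}$ is the Euclidean Sobolev space. See \cite{F,RS}.
\end{itemize}

\subsection{The obstacle problem}

A \emph{solution} is a continuous $u\in\mathscr L^{1,2}_{loc}$ satisfying \eqref{op} weakly. We always write $D=\sqrt{2u}$. Solutions with given non-negative Lipschitz boundary values are obtained by minimizing $\int(\frac12|\nH u|^2+u)$ among non-negative functions. If $u$ is a solution in $B(p,4t)$ and $p\in\cF(u)$, then by \cite{DGS}
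\begin{equation}\label{growth}
ct^2\le\sup_{B(p,t)}u\le Ct^2,
\end{equation}
and the lower bound also holds for $p\in\Om(u)$. For a smooth function $\Phi$ we set
\[
\cN\Phi=\tfrac12\DH(\Phi^2)=\Phi\DH\Phi+|\nH\Phi|^2 .
\]
Then $\cN D=1$ in $\Om(u)$, and
\begin{equation}\label{expand}
\cN(\Phi+h)=\cN\Phi+\DH(\Phi h)+\cN h .
\end{equation}

\begin{lemma}\label{L:comp}
Let $u$ be a solution in a bounded open set $\cO$, and let $\Phi\in C^2(\overline\cO)$. If $\cN\Phi\le1$ in $\{\Phi>0\}$ and $D\le\Phi_+$ on $\pa\cO$, then $D\le\Phi_+$ in $\cO$. The same is true with all three inequalities reversed.
\end{lemma}

\begin{proof}
The function $U=\frac12\Phi_+^2$ satisfies $\DH U=(\cN\Phi)\chi_{\{\Phi>0\}}$. In the first case $\DH(u-U)\ge0$ in $\{u>U\}$, and in the second $\DH(U-u)\ge0$ in $\{U>u\}$. Apply the weak maximum principle.
\end{proof}

The boundary inequalities may be understood pointwise, or for $u$ and $U$ in the sense of $\mathscr L^{1,2}_0$. We shall write
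\[
D\sim_\ve P\qquad\text{to mean}\qquad (P-\ve)_+\le D\le(P+\ve)_+ .
\]

\begin{lemma}\label{L:reg}
\begin{itemize}
\item[(a)] If $p_0$ is regular and $\ve>0$, then $t^{-1}D(p_0\,\delta_t\cdot)\sim_\ve\ell$ in $B(1)$ for some small $t$.
\item[(b)] If $\Om(u)=\{F>0\}$ near $p_0\in\cF(u)$, where $F\in C^1$ and $\nH F(p_0)\ne0$, then $p_0$ is regular.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The rescalings of $D$ converge uniformly to $\ell_+$. By the lower bound in \eqref{growth} they eventually vanish in $B(1)\cap\{\ell\le-\ve/2\}$.

(b) The rescaled positivity sets converge to a half-space $\{\ell>0\}$. By \eqref{growth} and (L1), a subsequence of the rescalings of $u$ converges to a function $u_0$ of quadratic growth, with $\DH u_0=\chi_{\{\ell>0\}}$ and $u_0=0$ in $\{\ell\le0\}$. By (L1), $u_0-\frac12\ell_+^2$ is a polynomial. It vanishes on a half-space, and hence identically.
\end{proof}

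\section{Some basic regularity estimates}\label{S:basic}

In this section we show that flat solutions are smooth up to the free boundary, with uniform bounds. The uniformity will be needed again in Section \ref{S:sharp}.

Fix $k\ge1$. Let $\cM_k$ be the set of $P\in\cP_k^0$ such that the polynomial $\cN P-1$ has no terms of homogeneous degree less than $k$. For $P\in\cM_k$, the part $\ell_P$ of degree one is a unit linear function. Write $g_\rho=\rho^{-1}g\circ\delta_\rho$. Since $\cN(P_\rho)=(\cN P)\circ\delta_\rho$, the set $\cM_k$ is invariant under $P\mapsto P_\rho$, and for $\rho\le1$
\begin{equation}\label{scale}
\|\cN P_\rho-1\|\le C\rho^k\|\cN P-1\|,\qquad\|P_\rho-\ell_P\|\le C\rho\|P-\ell_P\| .
\end{equation}

\begin{lemma}\label{L:poly}
For every unit linear function $\ell$, the map $Q\mapsto\DH(\ell Q)$ sends $\cP_k^0$ onto $\cP_{k-1}$. If $P\in\cP_k^0$ is sufficiently close to $\ell$, there is $P'\in\cM_k$ with $\|P'-P\|\le C\|\cN P-1\|$.
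\end{lemma}

\begin{proof}
In adapted coordinates $\DH=\pa_x^2+\Delta'$, where $\Delta'$ lowers the degree in $w$. Let $\mathcal I$ denote double integration in $x$ starting from $0$. For $S\in\cP_{k-1}$ the sum $v=\sum_{i\ge0}(-\mathcal I\Delta')^i\mathcal IS$ is finite. It belongs to $\cP_{k+1}$, is divisible by $x^2$, and solves $\DH v=S$. Take $Q=v/x$.

Now $\cM_k$ is the zero set of the polynomial map that assigns to $P$ the part of $\cN P-1$ of degree less than $k$. By \eqref{expand}, the differential of this map at $\ell$ is $Q\mapsto\DH(\ell Q)$. The second claim thus follows from the implicit function theorem, uniformly in $\ell$ by compactness.
\end{proof}

\begin{lemma}\label{L:improve}
There are $\rho,\eta\in(0,1/2)$ and $C>0$, depending only on $\G$ and $k$, with the following property. Let $u$ be a solution in $B(1)$ with $e\in\cF(u)$. Suppose that $P\in\cM_k$ and $0<\ve\le\eta$ satisfy
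\begin{equation}\label{hyp}
\|P-\ell_P\|\le\eta,\qquad\|\cN P-1\|\le\eta\ve,\qquad D\sim_\ve P\ \text{ in }B(1).
\end{equation}
Then there is $P'\in\cM_k$, with $\|P'-P\|\le C\ve$, such that \eqref{hyp} holds for $D_\rho$, $P'_\rho$ and $\rho^{k-1/2}\ve$ in place of $D$, $P$ and $\ve$.
\end{lemma}

\begin{proof}
The constants $C$ below do not depend on $\rho$, which is fixed at the end. It suffices to consider a sequence $u_j,P_j,\ve_j$ satisfying \eqref{hyp} with $\eta_j\to0$, and to obtain the conclusion along a subsequence. We may assume that $\ell_j:=\ell_{P_j}\to\ell$, and we use coordinates adapted to $\ell=x$.

Let $v_j=(u_j-\frac12P_j^2)/\ve_j$. On compact subsets of $B(1)\cap\{x>0\}$ we have $\DH v_j\to0$ uniformly and $|v_j|\le P_j+\ve_j$. Thus a subsequence converges there to a harmonic function $v$ with $|v|\le x$. By (L1) the horizontal gradient of $v$ is bounded in $B(7/8)\cap\{x>0\}$. By (L2), $h=v/x$ is smooth up to $\{x=0\}$. We extend it smoothly to $B(3/4)$, so that $|h|\le2$ and $\|h\|_{C^{k+1}}\le C$. Note that
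\begin{equation}\label{conv}
(D_j-P_j)/\ve_j\to h\quad\text{locally uniformly in }B(3/4)\cap\{x>0\}.
\end{equation}
We claim that for every $\theta\in(0,1)$ and all large $j$
\begin{equation}\label{sand}
D_j\sim_{\theta\ve_j}P_j+\ve_jh\quad\text{in }B(1/2).
\end{equation}
By \eqref{conv} and \eqref{hyp}, it suffices to prove this for $|x|<\delta$, where $\delta>0$ is as small as we please. Choose an open set $\mathcal W\subset\R^{N-1}$ such that, for all small $\delta$, the strip $\cO=\{|x|<\delta\}\times\mathcal W$ contains $B(1/2)\cap\{|x|<\delta\}$ and has its closure in $B(3/4)$. We can arrange that there is a smooth $\psi(w)\ge0$ which vanishes on $B(1/2)\cap\cO$ and is at least $3$ on $\pa\mathcal W$. Put
\[
b=\psi(w)+\tfrac\theta2-x,\qquad\Phi_j^\pm=P_j+\ve_j(h\pm b).
\]
For small $\delta$ we have in $\cO$
\[
\tfrac\theta4\le b-\psi\le\theta,\qquad\DH(xb)=x\DH\psi-2\le-1,\qquad|\DH(xh)|\le\tfrac12 .
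\]
By \eqref{expand}, $\cN\Phi_j^\pm=1+\ve_j\big(\DH(xh)\pm\DH(xb)+o(1)\big)$. Hence $\cN\Phi^+_j<1<\cN\Phi_j^-$ for large $j$. Moreover, $(\Phi_j^-)_+\le D_j\le(\Phi_j^+)_+$ on $\pa\cO$. Indeed, on $\{x=\delta\}$ this follows from \eqref{conv}, on $\{x=-\delta\}$ the three functions vanish, and for $w\in\pa\mathcal W$ it follows from \eqref{hyp}. Lemma \ref{L:comp} now gives \eqref{sand}.

Since $e\in\cF(u_j)$ and $P_j(e)=0$, \eqref{sand} forces $h(e)=0$. Let $Q\in\cP_k^0$ be the Taylor polynomial of $h$ at $e$ of homogeneous degree $k$. Then $\|Q\|\le C$ and $|h-Q|\le C\rho^{k+1}$ in $B(\rho)$. Also, $\DH(\ell Q)=0$ by homogeneity. By the surjectivity in Lemma \ref{L:poly} there are $Q_j\to Q$ in $\cP_k^0$ with $\DH(\ell_jQ_j)=0$. From \eqref{expand} and \eqref{hyp},
\[
\|\cN(P_j+\ve_jQ_j)-1\|\le C\eta_j\ve_j .
\]
Lemma \ref{L:poly} provides $P_j'\in\cM_k$ at distance at most $C\eta_j\ve_j$ from $P_j+\ve_jQ_j$. In particular, $\|\cN P_j'-1\|\le C\eta_j\ve_j$ and $\|P'_j-\ell_{P_j'}\|\le C\eta_j$. By \eqref{sand} with $\theta=\rho^{k+1}$, for large $j$ we have $D_j\sim_{C\rho^{k+1}\ve_j}P_j'$ in $B(\rho)$. In view of \eqref{scale}, the conclusion holds if $\rho$ is fixed so that $C\rho^{1/2}\le1$.
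\end{proof}

\begin{proposition}\label{P:smooth}
There are constants $\ve_0>0$ and $C_\gamma$, depending only on $\G$ and $\gamma$, such that if $u$ is a solution in $B(1)$ with $D\sim_{\ve_0}\ell$ in $B(1)$, then
\[
|\nH D-\nH\ell|\le\tfrac14,\qquad|\pa^\gamma D|\le C_\gamma\qquad\text{in }\Om(u)\cap B(1/8).
\]
\end{proposition}

\begin{proof}
Let $q\in\cF(u)\cap B(1/2)$. Then $2D(q\,\delta_{1/2}\cdot)\sim_{4\ve_0}\ell$ in $B(1)$. Iterating Lemma \ref{L:improve} with $k=1$, we find a unit linear function $\ell_q$ with $\|\ell_q-\ell\|\le C\ve_0$ and
\begin{equation}\label{first}
D(q\,\cdot)\sim_{C\ve_0t^{3/2}}\ell_q\quad\text{in }B(t),\qquad 0<t\le\tfrac12 .
\end{equation}
For any $k$, \eqref{first} shows that \eqref{hyp} holds with $P=\ell_q$ at some scale $t_k$ independent of $u$ and $q$. We iterate the lemma from that scale. In the variables of that scale, the $i$-th correction has size $C\rho^{i(k+1/2)}$ on $B(\rho^i)$, so the polynomials converge. We obtain $P\in\cM_k$ with $\|P\|\le C_k$ and
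\begin{equation}\label{higher}
D(q\,\cdot)\sim_{C_kt^{k+1/2}}P\quad\text{in }B(t),\qquad0<t\le t_k .
\end{equation}
By \eqref{first}, $\ell_P=\ell_q$.

Let $p\in\Om(u)\cap B(1/8)$. Its distance $d$ from $\{u=0\}$ is at most $1/8+\ve_0$, and it is attained at some $q\in\cF(u)\cap B(1/2)$. Put $\tilde D=d^{-1}D(q\,\delta_d\cdot)$ and $p'=\delta_{1/d}(q^{-1}p)$. Since $\tilde D>0$ in $B(p',1)$, \eqref{first} gives $\ell_q(p')\ge1-C\ve_0$. Thus in $B(p',1/2)$ we have $\tilde D,\ell_q\ge1/4$, and $\tilde D^2-\ell_q^2$ is harmonic and $O(\ve_0)$. By (L1) all derivatives of $\tilde D$ are bounded in $B(p',1/4)$, and $|\nH\tilde D(p')-\nH\ell_q|\le C\ve_0$. This proves the first inequality. It also proves the second when $d$ is bounded below.

If $d$ is small in terms of $k$, then in $B(p',1/2)$ the function $\tilde D^2-P_d^2$ is $O(d^{k-1/2})$ by \eqref{higher}. Its horizontal Laplacean is the polynomial $2(1-\cN P_d)=O(d^k)$. We apply (L1), divide by $\tilde D+P_d$, and scale back, obtaining
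\[
|X^ID(p)-(X^IP)(q^{-1}p)|\le C_kd^{k+1/2-|I|},\qquad|I|\le k .
\]
Hence all the $X^ID$ are uniformly bounded, and so are the Euclidean derivatives.
\end{proof}

Fix $R>0$ so small that $\{|x|\le2R,\ |w|\le R\}\subset B(1/8)$ in all adapted coordinates, and assume that $\ve_0<R$. In the situation of Proposition \ref{P:smooth} we have $\pa_xD\ge3/4$ wherever $D>0$ in this box. The equation $D(x,w)=s$ therefore defines the \emph{hodograph function}
\[
x=V(s,w),\qquad0<s\le R,\quad|w|\le R .
\]
All its derivatives are uniformly bounded, so it is smooth up to $s=0$, and $c\le V_s\le C$. In the box, $\Om(u)=\{x>\phi(w)\}$ with $\phi=V(0,\cdot)$. Since $X_1=\pa_x$, this graph is non-characteristic.

\section{Proof of Theorem \ref{main}}\label{S:main}

By Lemma \ref{L:reg}(a) and a rescaling, we may assume that $p_0=e$ and that Proposition \ref{P:smooth} applies. By the inverse function theorem in $G^r$, it suffices to prove that $V$ is of class $G^r$ near the origin, up to $s=0$. We first introduce the norms and prove a product estimate.

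For $0<\delta\le1/2$ let
\[
\cQ_\delta=\{0<s<R(1-\delta),\ |w|<R(1-\delta)\},\qquad\|g\|_\delta^2=\int_{\cQ_\delta}g^2s^2\,ds\,dw .
\]
In this section $\pa^\gamma=(\kappa\pa_s)^{\gamma_0}\pa_w^{\gamma'}$, where $\kappa\in(0,1]$ is fixed in Step 5. By the Hardy and Sobolev inequalities, with $n_*=N+1$,
\begin{equation}\label{sob}
\sup_{\cQ_\delta}|g|\le C\sum_{|\gamma|\le n_*}\|\pa^\gamma g\|_\delta .
\end{equation}
Let $j_0=n_*+4$ and $n_0=4j_0$. Given $A\ge1$, define
\[
m_j=m_j(\delta)=(A\delta^{-r})^{j'}(j'!)^r,\qquad j'=(j-j_0)_+ .
\]
This sequence is non-decreasing, and
\begin{equation}\label{ratio}
(j/\delta)^rm_{j-1}\le CA^{-1}m_j\qquad\text{for }j>j_0 .
\end{equation}
Constants denoted by $C$ may depend on $V$ and $\kappa$, but never on $A$, $\delta$, or the order of differentiation.

\begin{lemma}\label{L:leib}
Let $a,a'\in\{1,2\}$ and $|\gamma|=n\ge n_0$. Suppose that $\|\pa^\mu g_i\|_\delta\le C_im_{|\mu|+a}$ for $|\mu|\le n-a'$ and $i=1,2$. In Leibniz's formula for $\pa^\gamma(g_1g_2)$, consider the terms in which each factor carries at least $a'$ derivatives. Their sum has norm at most $CC_1C_2\,n^{a'}m_{n+a-a'}$.
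\end{lemma}

\begin{proof}
By symmetry we may assume that $g_1$ carries $j=i+a'\le n/2$ derivatives, with $i\ge0$. The binomial coefficients of these terms add up to $\binom nj$. By \eqref{sob}, the first factor is bounded pointwise by
\[
CC_1m_{j+n_*+a}\le CC_1(A\delta^{-r})^i(i!)^r .
\]
Put $n'=n+a-a'-j_0$. Then $n'-i\ge n/4$, and the second factor has norm at most $C_2(A\delta^{-r})^{n'-i}((n'-i)!)^r$. The product of the two bounds is $CC_1C_2\,m_{n+a-a'}\binom{n'}{i}^{-r}$. On the other hand,
\[
\binom nj\le n^{a'}\binom ni\le4^{j_0+2}\,n^{a'}\binom{n'}i .
\]
Since $r\ge2$, we have $\sum_i\binom{n'}{i}^{1-r}\le3$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We divide the proof into six steps.

\medskip\noindent\textbf{Step 1. The equation for $V$.}
Define
\[
\cY_1=\pa_s,\qquad\cY_j=\sum_lb_{jl}(V,w)\pa_{w_l},\qquad q_j=\cY_jV\qquad(j\ge2).
\]
By \eqref{coord}, in the variables $(s,w)$ we have
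\begin{equation}\label{fields}
X_1=V_s^{-1}\cY_1,\qquad X_j=\cY_j-q_jV_s^{-1}\cY_1 .
\end{equation}
Since $u=s^2/2$, it follows that $X_1u=s/V_s$ and $X_ju=-sq_j/V_s$. Multiplying $\DH u=1$ by $s$, we find
\begin{equation}\label{eq}
\pa_s(s^2G_1)+s^2\sum_{j\ge2}\cY_jG_j=0,\qquad G_1=\frac12\Big(1-\frac{1+|q|^2}{V_s^2}\Big),\quad G_j=\frac{q_j}{V_s}.
\end{equation}
Observe that $G=(G_1,\dots,G_m)=(\nabla\Lambda)(\cY V)$, where
\[
\Lambda(\tau,q)=\frac12\Big(\tau+\frac{1+|q|^2}{\tau}\Big).
\]
The Hessian $[\Lambda_{ij}]$ is positive definite for $\tau>0$. Hence it is uniformly positive definite on the range of $\cY V$.

Fix $C_0$ with $\|\pa^\gamma V\|_\delta\le C_0$ for $|\gamma|\le j_0$ and all $\delta$. Consider the statement
\begin{equation}\tag{$H_k$}
\|\pa^\gamma V\|_\delta\le C_0m_{|\gamma|}(\delta)\qquad\text{for }|\gamma|\le k,\quad0<\delta\le\tfrac12 .
\end{equation}
In Steps 2--5 we find $A_0$, independent of $k$, such that for $A\ge A_0$ and $k>j_0$ the statement $(H_k)$ implies
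\begin{equation}\label{half}
\|\pa^\gamma V\|_\delta\le\tfrac12C_0m_k(\delta)\qquad\text{for }|\gamma|=k,\quad0<\delta\le\tfrac12 .
\end{equation}
Since $V$ is smooth, \eqref{half} holds for $k\le n_0+2$ once $A$ is large. We thus assume $(H_k)$ with $k>n_0+2$.

\medskip\noindent\textbf{Step 2. Nonlinear expressions.}
Let $a\in\{1,2\}$. Let $F$ be a polynomial in $s$, $w$, $1/V_s$ and the derivatives of $V$ of order at most $a$. For $|\mu|=a$ denote by $F_\mu$ the partial derivative of this expression with respect to $\pa^\mu V$. We claim that, for $A$ large and $|\gamma|=n\ge1$,
\begin{equation}\label{top}
\Big\|\pa^\gamma F-\sum_{|\mu|=a}F_\mu\,\pa^{\gamma+\mu}V\Big\|_\delta\le C_F\,n\,m_{n+a-1}\qquad\text{if }n+a-1\le k .
\end{equation}
Together with \eqref{ratio}, this implies
\begin{equation}\label{all}
\|\pa^\gamma F\|_\delta\le C_F\,m_{n+a}\qquad\text{if }n+a\le k .
\end{equation}
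For $n<n_0$ both bounds follow from smoothness. By Lemma \ref{L:leib} with $a'=1$, the set of $F$ satisfying \eqref{top} is closed under sums and products. It clearly contains $s$, $w$ and the derivatives of $V$ of order at most $a$. It remains to consider $W=1/V_s$.

Choose $C_W$ large, and suppose that $\|\pa^\mu W\|_\delta\le C_Wm_{|\mu|+1}$ for $|\mu|<n$, where $n_0\le n\le k$. Lemma \ref{L:leib}, applied to $WV_s=1$, gives
\[
\|\pa^\gamma W+W^2\pa^\gamma V_s\|_\delta\le CC_W\,n\,m_n\le CC_WA^{-1}m_{n+1}.
\]
If $n<k$, it follows that $\|\pa^\gamma W\|_\delta\le(C+CC_WA^{-1})m_{n+1}$. This closes the induction on $n$ when $C_W$ and $A$ are large. The last display is then \eqref{top} for $W$ with $a=1$. The case $a=2$ follows from the bound on $\pa^\gamma W$.

\medskip\noindent\textbf{Step 3. The energy estimate.}
We claim that for $n_0\le n\le k$
\begin{equation}\label{cacc}
\|\cY\pa_w^\beta V\|_\delta\le C\,\frac n\delta\,m_n(\delta),\qquad|\beta|=n .
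\end{equation}
Let $h=\delta/n$ and $\delta'=\delta-h$, and note that $m_j(\delta')\le Cm_j(\delta)$ for $j\le n$. Let $0\le\eta\le1$ be a smooth function on $\{s\ge0\}$ which equals $1$ on $\cQ_\delta$, vanishes outside $\overline{\cQ_{\delta'}}$, and satisfies $|\nabla\eta|\le C/h$. Write $\|\cdot\|=\|\cdot\|_{\delta'}$, and set
\[
S=\max_{|\beta|=n}\|\eta\,\cY\pa_w^\beta V\| .
\]
Let $f=\pa_w^\beta V$ realize this maximum. By \eqref{top} with $a=1$,
\begin{equation}\label{Gj}
\pa_w^\beta G_j=\sum_i\Lambda_{ji}\cY_if+E_j,\qquad\|E_j\|\le Cn\,m_n .
\end{equation}
The same formula holds for the other multi-indices of length $n$. Hence $\|\eta\,\pa_w^{\beta'}G\|\le C(S+nm_n)$ whenever $|\beta'|=n$.

For $j\ge2$ write $\pa_w^\beta(\cY_jG_j)=\cY_j\pa_w^\beta G_j+R_j$. Here $R_j$ collects the terms of $\sum_l\pa_w^\beta\big(b_{jl}(V,w)\,\pa_{w_l}G_j\big)$ in which $b_{jl}(V,w)$ is differentiated. They are of three kinds.
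\begin{itemize}
\item If $b_{jl}$ carries exactly one derivative, then $G_j$ carries $n$ tangential derivatives. These terms contribute at most $Cn(S+nm_n)$ to $\|\eta R_j\|$.
\item If both factors carry at least two derivatives, the contribution is at most $Cn^2m_n$. This follows from \eqref{all} and Lemma \ref{L:leib} with $a=a'=2$.
\item If $\pa_{w_l}G_j$ carries at most one derivative, the contribution is again at most $Cn^2m_n$. This follows from \eqref{top} for $F=b_{jl}(V,w)$ and $a=1$, in which case $F_\mu=0$.
\end{itemize}
Thus $\|\eta R_j\|\le Cn(S+nm_n)$. Differentiating \eqref{eq}, we get
\[
\sum_{j=1}^m\cY_j\big(s^2\pa_w^\beta G_j\big)=-s^2\sum_{j\ge2}R_j .
\]
Multiply by $\eta^2f$ and integrate by parts. There is no boundary term at $s=0$, and the $\cY_j$ have bounded divergence. Using \eqref{Gj}, the positivity of $[\Lambda_{ij}]$, and the bounds $\|f\|\le Cm_n$ and $n\le h^{-1}$, we obtain
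\[
S^2\le Ch^{-1}m_n\,(S+h^{-1}m_n).
\]
This proves \eqref{cacc}.

\medskip\noindent\textbf{Step 4. Derivatives with $\gamma_0\le1$.}
If $\gamma_0=1$, then \eqref{cacc} with $n=k-1$ and \eqref{ratio} give $\|\pa^\gamma V\|_\delta\le CA^{-1}m_k$. This yields \eqref{half} for $A$ large.

Let now $\gamma_0=0$. Write $f=\pa^\gamma V=\pa_{w_l}g$, where $g$ is a derivative of $V$ of order $k-1$. Take $h$, $\delta'$, $\eta$ as in Step 3, with $n=k$. Extend $F=s\eta f$ by zero to a Lipschitz function on $\R^N$. The hodograph map extends to a diffeomorphism across $s=0$. Thus, by \eqref{fields}, we may apply (L3) to $F$ with the fields $\cY_j$. We also have Hardy's inequality $\|\eta f\|_{L^2(s>0)}\le2\|s\,\pa_s(\eta f)\|_{L^2(s>0)}$. Combining these with \eqref{cacc} on $\cQ_{\delta'}$, we find
\[
\|F\|_{H^{1/r}}\le C\big(\|\cY(\eta f)\|_{\delta'}+\|f\|_{\delta'}\big)\le Ch^{-1}m_k .
\]
Split the Fourier transform of $F$ at $|\xi|=\lambda$. For the low frequencies use the identity $F=\pa_{w_l}(s\eta g)-s(\pa_{w_l}\eta)g$. This gives
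\[
\|f\|_\delta\le\|F\|_{L^2}\le\lambda^{-1/r}\|F\|_{H^{1/r}}+(\lambda+Ch^{-1})\|g\|_{\delta'} .
\]
Choose $\lambda=(\ve h)^{-r}$ with $\ve\in(0,1)$. By \eqref{ratio},
\[
\|f\|_\delta\le C\ve\,m_k+C(\ve h)^{-r}m_{k-1}\le C(\ve+\ve^{-r}A^{-1})\,m_k .
\]
We obtain \eqref{half} by taking first $\ve$ small and then $A$ large.

\medskip\noindent\textbf{Step 5. Derivatives with $\gamma_0\ge2$.}
Put $\mathcal B=\sum_{j\ge2}\cY_jG_j$. Integration of \eqref{eq} from $s=0$ gives $G_1=-s\int_0^1\theta^2\mathcal B(\theta s,w)\,d\theta$. Substituting this in \eqref{eq}, we get
\[
\pa_sG_1=-\mathcal B+2\int_0^1\theta^2\mathcal B(\theta s,w)\,d\theta .
\]
Since $\|g(\theta\cdot,\cdot)\|_\delta\le\theta^{-3/2}\|g\|_\delta$, it follows that $\|\pa^\mu\pa_sG_1\|_\delta\le3\|\pa^\mu\mathcal B\|_\delta$ for every $\mu$. Take $|\mu|=k-2$, and apply \eqref{top} with $a=2$ to both sides. The coefficient of $V_{ss}$ in $\pa_sG_1$ is $\Lambda_{11}\ge c$, whereas $\mathcal B$ does not contain $V_{ss}$. Therefore
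\[
\|\pa^\mu V_{ss}\|_\delta\le C_1\max_{l,l'}\big(\|\pa^\mu\pa_s\pa_{w_l}V\|_\delta+\|\pa^\mu\pa_{w_l}\pa_{w_{l'}}V\|_\delta\big)+Ck\,m_{k-1},
\]
where $C_1\ge1$ does not depend on $\kappa$. Multiplying by $\kappa^2$ and using $(H_k)$, we find
\[
\|\pa^\mu(\kappa\pa_s)^2V\|_\delta\le2C_1\kappa\,C_0m_k+CA^{-1}m_k .
\]
We fix $\kappa=1/(8C_1)$, and \eqref{half} follows for $A$ large.

\medskip\noindent\textbf{Step 6. Conclusion.}
Given $k$, let $A_k$ be the least $A\ge A_0$ for which $(H_k)$ holds. It is finite because $V$ is smooth on the closure of the domain. With $A=A_k$, inequality \eqref{half} holds at each of the orders $j_0+1,\dots,k$. If $A_k>A_0$, we could then decrease $A$ slightly and keep $(H_k)$, which is a contradiction. Thus $(H_k)$ holds with $A=A_0$ for every $k$. Taking $\delta=1/2$ and using \eqref{sob}, we conclude that $V$ is of class $G^r$ on $\overline{\cQ_{1/2}}$.
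\end{proof}

\section{Non-analytic solutions of the Dirichlet problem}\label{S:lin}

In this section $\He$ is a Heisenberg group of dimension $2n+1$, $n\ge1$, with an arbitrary horizontal Laplacean. We use coordinates $(x,y,z,t)$, where $z=(z_2',z_2'',\dots,z_n',z_n'')$ is absent if $n=1$. The fields are
\begin{equation}\label{heis}
X_1=\pa_x,\quad X_2=\pa_y+x\pa_t,\quad X_{2j-1}=\pa_{z_j'},\quad X_{2j}=\pa_{z_j''}+\lambda_jz_j'\pa_t\quad(2\le j\le n),
\end{equation}
with $\lambda_j>0$. These are adapted coordinates, with $w=(y,z,t)$. All functions will be periodic in $t$, so we let $t\in\T=\R/2\pi\mathbb Z$. We set
\[
\cO_\rho=\{|x|<\rho,\ |(y,z)|<\rho\}\times\T,\qquad\mathscr C=\{y=0,\ z=0\}\times\T .
\]
Our goal is the following result.

\begin{proposition}\label{P:lin}
There is $\ve_1>0$, depending only on \eqref{heis}, with the following property. Let $1<\sigma<2$, and let $\phi\in G^\sigma(\R^{2n-1}\times\T)$ have compact support and satisfy $\|\phi\|_{C^4}\le\ve_1$. Then there is a real function $v\in C^\infty(\overline{\cO_1}\cap\{x\ge\phi\})$ such that
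\[
\DH v=0\ \text{ for }x>\phi,\qquad v=0\ \text{ for }x=\phi,
\]
and such that $w\mapsto X_1v(\phi(w),w)$ is not of class $G^\sigma$ in any neighborhood of $\mathscr C$.
\end{proposition}

\subsection{The half-space}

For $k\in\mathbb Z$ let $X_{j,k}$ be obtained from $X_j$ by replacing $\pa_t$ with $ik$. Let $H_k=-\sum_jX_{j,k}^2$ be the self-adjoint operator in $L^2(\{x>0\}\subset\R^{2n})$ with the Dirichlet condition. The part of $H_1$ acting on $z$ is a Landau Hamiltonian. Its spectrum is a discrete set $\Sigma\subset[0,\infty)$, and $E_0=\min\Sigma$ has an eigenfunction $\psi$ in the Schwartz class. For $n=1$ we put $\Sigma=\{0\}$ and $\psi=1$.

For $E\ge0$ let $U_E$ be a non-trivial solution of
\[
U''=(\zeta^2+E)U
\]
that decays as $\zeta\to+\infty$. This is a parabolic cylinder function, see \cite[Chapter 12]{DLMF}. It is entire of order two. On each horizontal half-line along which $\operatorname{Re}\zeta\to+\infty$ it decays rapidly with all its derivatives, and it spans the $L^2$ solutions.

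The function $U_E$ has a complex zero. Otherwise, by Hadamard's theorem, $U_E=e^{a\zeta^2+b\zeta+c}$ and $(2a\zeta+b)^2+2a=\zeta^2+E$. The decay would force $a=-1/2$, and then $E=-1$, which is false. We fix a zero $\zeta_0$ of $U_{E_0}$. It is simple, by uniqueness for the differential equation. For $k\ge1$ the function
\begin{equation}\label{mode}
\mathbf e_k=e^{ikt+i\zeta_0\sqrt k\,y}\,U_{E_0}(\sqrt k\,x+\zeta_0)\,\psi(\sqrt k\,z)
\end{equation}
is harmonic and vanishes on $\{x=0\}$.

Fix $\beta>|\operatorname{Im}\zeta_0|$ such that no $U_E$ with $E\in\Sigma$ has a zero on the lines $|\operatorname{Im}\zeta|=\beta$. This excludes only countably many values. Given an integer $k_0\ge1$, put
\[
\omega_k=\max(|k|,k_0)^{1/2},\qquad M_k=\begin{cases}(\beta^2+1)k_0,&|k|<k_0,\\0,&|k|\ge k_0.\end{cases}
\]

\begin{lemma}\label{L:res}
Let $\tau=\pm\beta\omega_k$. For every $f\in L^2$ there is a unique $g$ in the domain of $H_k$ with $(H_k-2\tau X_{2,k}-\tau^2+M_k)g=f$. It satisfies
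\[
\sum_{|I|\le2}\omega_k^{2-|I|}\|X^I_kg\|_{L^2}\le C\|f\|_{L^2},
\]
where $C$ is independent of $k$ and $k_0$.
\end{lemma}

The operator in the lemma is $e^{-\tau y}(H_k+M_k)e^{\tau y}$.

\begin{proof}
The adjoint is obtained by changing the sign of $\tau$, so it suffices to prove the estimate. Write $\|\cdot\|$ for the $L^2$ norm. Since $X_{2,k}$ is skew-symmetric,
\begin{equation}\label{real}
\sum_j\|X_{j,k}g\|^2+(M_k-\tau^2)\|g\|^2=\operatorname{Re}\langle f,g\rangle .
\end{equation}
We first show that $\omega_k^2\|g\|\le C\|f\|$. For $|k|<k_0$ this follows from \eqref{real}. For $|k|\ge k_0$, complex conjugation and scaling reduce it to the case $k=1$, $\tau=\pm\beta$. We take the Fourier transform in $y$ and the spectral decomposition in $z$. We then have to prove
\[
\|g\|_{L^2(\eta,\infty)}\le C\big\|-g''+((\xi-i\tau)^2+E)g\big\|_{L^2(\eta,\infty)},\qquad g(\eta)=0,
\]
uniformly in $\eta\in\R$ and $E\in\Sigma$. For $E\ge\beta^2+1$ this follows by taking real parts, and only finitely many $E$ remain.

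Suppose that for one of them the estimate fails along a sequence $\eta_j$, $g_j$ with $\|g_j\|=1$. Extend $g_j$ by zero. Taking real parts, we see that $g_j'$ and $\xi g_j$ are bounded in $L^2(\R)$. Hence $\eta_j$ is bounded above, and a subsequence of $g_j$ converges in $L^2(\R)$ to some $g\ne0$. If $\eta_j\to\eta\in\R$, then $g$ is a multiple of $U_E(\xi-i\tau)$ on $(\eta,\infty)$, and $g(\eta)=0$. This contradicts the choice of $\beta$. If $\eta_j\to-\infty$, then $g$ is a multiple of both $U_E(\xi-i\tau)$ and $U_E(-\xi+i\tau)$. In this case $U_E$ decays at both ends of the real axis, and so $\int_\R(|U_E'|^2+(\xi^2+E)|U_E|^2)=0$, which is absurd.

Now \eqref{real} gives $\omega_k\|X_{j,k}g\|\le C\|f\|$, and the equation gives $\|H_kg\|\le C\|f\|$. For the second derivatives we may assume that $g$ is smooth, has compact support, and vanishes on $\{x=0\}$, since such functions form a core for $H_k$. For $j\ge2$ the function $X_{j,k}g$ also vanishes on $\{x=0\}$. The commutators $[X_{i,k},X_{j,k}]$ are constants of size $O(|k|)$, and therefore
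\[
\sum_i\|X_{i,k}X_{j,k}g\|^2=\langle H_kX_{j,k}g,X_{j,k}g\rangle\le\|H_kg\|\,\|X_{j,k}^2g\|+C|k|\sum_i\|X_{i,k}g\|^2 .
\]
Since $|k|\le\omega_k^2$, this bounds $X_{i,k}X_{j,k}g$ for $j\ge2$. The remaining second derivatives are recovered from the commutators and from $H_kg$.
\end{proof}

We introduce two Hilbert spaces $\mathcal F$ and $\mathcal E$ of formal Fourier series $\sum_kv_k(x,y,z)e^{ikt}$ on $\{x>0\}$. Their norms are
\[
\|f\|_{\mathcal F}^2=\sum_k\|e^{\beta(2-|y|)\omega_k}f_k\|_{L^2}^2,\qquad
\|v\|_{\mathcal E}^2=\sum_k\sum_{|I|\le2}\omega_k^{4-2|I|}\|e^{\beta(2-|y|)\omega_k}X_k^Iv_k\|_{L^2}^2 ,
\]
and in $\mathcal E$ we require that each $v_k$ vanish on $\{x=0\}$. For $|y|<2$ the elements of $\mathcal E$ are functions with two horizontal derivatives in $L^2$. Let $M$ be the Fourier multiplier with symbol $M_k$, and let $L_0=\DH-M$.

The operator $L_0:\mathcal E\to\mathcal F$ has a right inverse $\mathcal R$ whose norm is bounded independently of $k_0$. To construct it, split each $f_k$ into its restrictions $f_k^\pm$ to $\{\pm y>0\}$. Solve for $f_k^\pm$ by Lemma \ref{L:res}, after conjugating by $e^{\tau y}$ with $\tau=\pm\beta\omega_k$. The bound follows because $e^{-\beta\omega_k|y|}\le e^{-\tau y}$ everywhere, with equality on the support of $f_k^\pm$.

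\subsection{Proof of Proposition \ref{P:lin}}

The constants $C$ and $c_0$ below do not depend on $\phi$, $\sigma$ or $k_0$.

\medskip\noindent\textbf{Step 1. Straightening the boundary.}
We use the standard suspension of a contact isotopy. Write $q=(z,t)$ and $\vartheta_0=dt-\sum_j\lambda_jz_j'\,dz_j''$. The fields \eqref{heis} span the kernel of $\vartheta=\vartheta_0-x\,dy$. For each $y$ consider the vector field in the variables $q$
\[
K_y=\phi\,\pa_t+\sum_{j\ge2}\lambda_j^{-1}\big((X_{2j}\phi)X_{2j-1}-(X_{2j-1}\phi)X_{2j}\big).
\]
It satisfies $\vartheta_0(K_y)=\phi$ and $\mathcal L_{K_y}\vartheta_0=\phi_t\,\vartheta_0$. Let $F_y$ be its flow in the time $y$, with $F_0=\mathrm{id}$. Then
\[
F_y^*\vartheta_0=\mu\vartheta_0,\qquad\mu(y,q)=\exp\int_0^y\phi_t(y',F_{y'}(q))\,dy' .
\]
Define
\[
\Psi(x,y,q)=\big(\phi(y,F_y(q))+\mu(y,q)x,\ y,\ F_y(q)\big).
\]
We have $\Psi^*\vartheta=\mu\vartheta_0+\phi\,dy-(\phi+\mu x)\,dy=\mu\vartheta$. Thus $\Psi$ is a diffeomorphism of class $G^\sigma$ that preserves the horizontal bundle and maps $\{x>0\}$ onto $\{x>\phi\}$. Its $C^3$ distance from the identity on $\cO_4$ is at most $C\ve_1$. In particular, $\Psi(\cO_2)\supset\overline{\cO_1}$ if $\ve_1$ is small. It follows that
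\[
(\DH v)\circ\Psi=\Big(\DH+\sum_{1\le|I|\le2}c_IX^I\Big)(v\circ\Psi),\qquad(X_1v)\circ\Psi=\mu^{-1}\pa_x(v\circ\Psi),
\]
where $c_I\in G^\sigma$ and $|c_I|\le C\ve_1$ in $\cO_3$. Let $0\le\chi(x,y,z)\le1$ be a cut-off function of class $G^\sigma$, equal to $1$ on $\cO_2$ and supported in $\cO_3$. Set
\[
P=\sum_I\chi c_IX^I,\qquad L=L_0+P+\chi M .
\]
In $\cO_2$ the operator $L$ is the pull-back of $\DH$ under $\Psi$.

\medskip\noindent\textbf{Step 2. The perturbation is small in the weighted spaces.}
This is the only step in which we use $\sigma<2$. Let $\hat c(l)$ be the Fourier coefficients in $t$ of $c=\chi c_I$. They are bounded by $A'e^{-a|l|^{1/\sigma}}$ for some $A',a>0$ depending on $\phi$. After conjugation by the weight, multiplication by $c$ has the matrix
\[
\hat c(k-k')\,e^{\beta(2-|y|)(\omega_k-\omega_{k'})}.
\]
On the support of $c$ we have $\big|2-|y|\big|\le2$. Moreover, with $l=k-k'$,
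\[
|\omega_k-\omega_{k'}|\le d_l:=\min\big(|l|^{1/2},\,|l|k_0^{-1/2}\big).
\]
By Schur's test, the norm of multiplication by $c$ in $\mathcal F$ is at most
\[
\|c\|_{L^\infty}+\sum_lA'e^{-a|l|^{1/\sigma}}\big(e^{2\beta d_l}-1\big).
\]
Since $1/\sigma>1/2$, the sum tends to zero as $k_0\to\infty$, by dominated convergence. We fix $k_0$, depending on $\phi$, so that $\|P\|_{\mathcal E\to\mathcal F}\le C\ve_1$. For $\ve_1$ small we then have $\|P\mathcal R\|\le1/2$.

The operator $\chi M:\mathcal E\to\mathcal F$ involves finitely many frequencies and a bounded region, so it is compact by Rellich's theorem. Hence $L\mathcal R=I+P\mathcal R+\chi M\mathcal R$ is a Fredholm operator. In particular, $L:\mathcal E\to\mathcal F$ has closed range.

\medskip\noindent\textbf{Step 3. Solutions of high frequency.}
For $k\ge k_0$ define the seminorm
\[
T_k(v)=k^{1/4}e^{2\beta\sqrt k}\,\|\pa_xv_k(0,\cdot)\|_{L^2(\{|(y,z)|\le k^{-1/2}\})} .
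\]
The inequality $|g(0)|^2\le\int_0^\infty(k^{1/2}|g|^2+k^{-1/2}|g'|^2)\,dx$, applied to $g=\pa_xv_k$, shows that $T_k(v)\le C\|v\|_{\mathcal E}$. Since $\beta>|\operatorname{Im}\zeta_0|$, the functions \eqref{mode} belong to $\mathcal E$. Let $\hat{\mathbf e}_k=\mathbf e_k/\|\mathbf e_k\|_{\mathcal E}$ for $k\ge k_0$. These functions are orthonormal and satisfy $L_0\hat{\mathbf e}_k=0$. By scaling, $T_k(\hat{\mathbf e}_k)$ is a constant $c_0$ independent of $k$. It is positive because $U_{E_0}'(\zeta_0)\ne0$. Put
\[
\tilde v^{(k)}=\hat{\mathbf e}_k-\mathcal R(I+P\mathcal R)^{-1}P\hat{\mathbf e}_k .
\]
Then $(L_0+P)\tilde v^{(k)}=0$, $\|\tilde v^{(k)}-\hat{\mathbf e}_k\|_{\mathcal E}\le C\ve_1$, and $\tilde v^{(k)}\to0$ weakly. Hence $L\tilde v^{(k)}=\chi M\tilde v^{(k)}\to0$ in norm. Since $L$ has closed range, the distance of $\tilde v^{(k)}$ from $\ker L$ tends to zero.

We now fix $\ve_1$ so small that, for all large $k$, there is $v^{(k)}\in\ker L$ with $\|v^{(k)}\|_{\mathcal E}\le2$ and $T_k(v^{(k)})\ge c_0/2$. By the uniform boundedness principle, there is $\tilde v\in\ker L$ with $\sup_kk\,T_k(\tilde v)=\infty$.

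The function $v=\tilde v\circ\Psi^{-1}$ is harmonic in $\Psi(\cO_2\cap\{x>0\})$, has finite energy, and vanishes on $\{x=\phi\}$. By (L2) it is smooth up to this hypersurface. Suppose that $\pa_x\tilde v(0,\cdot)$ were of class $G^\sigma$ near $\mathscr C$. Its $k$-th Fourier coefficient in $t$ would then be $O(e^{-ck^{1/\sigma}})$, uniformly for small $(y,z)$, and $kT_k(\tilde v)$ would tend to zero. This is false. Since $\Psi$ and $\mu$ are of class $G^\sigma$ and $F_0=\mathrm{id}$, the trace of $X_1v$ is not of class $G^\sigma$ near $\mathscr C$ either. The real or the imaginary part of $v$ is the required function. \qed

\section{Proof of Theorem \ref{sharp}}\label{S:sharp}

We keep the notation of Section \ref{S:lin}, and let $K=\{|(y,z)|\le1/2\}\times\T$. Let $\ve_2$ be a small multiple of $\ve_1$, to be fixed below. For $3/4<\rho\le1$, we call a solution $u$ in $\cO_\rho$ \emph{admissible} if $\Om(u)=\{x>\phi(w)\}$ with $\phi$ smooth, $D$ is smooth up to this graph, and
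\begin{equation}\label{adm}
\|\phi\|_{C^4}<\ve_2,\qquad\sup_{\Om(u)}\big(|D-x|+|X_1D-1|+|\DH D|\big)<\tfrac14 .
\end{equation}
The solution $\frac12x_+^2$ is admissible. By Lemma \ref{L:reg}(b), all free boundary points of an admissible solution are regular.

\begin{lemma}\label{L:pert}
Let $u$ be admissible in $\cO_\rho$. Suppose that near each point $\phi$ is of class $G^\sigma$ for some $\sigma<2$. Let $3/4<\rho'<\rho$ and $j\ge1$. Then there is an admissible solution $\tilde u$ in $\cO_{\rho'}$ such that $\|\tilde u-u\|_{L^\infty}+\|\tilde\phi-\phi\|_{C^j}$ is as small as we please, and such that for some multi-index $\gamma$
\begin{equation}\label{wit}
\sup_K|\pa^\gamma\tilde\phi|>j^{|\gamma|+1}(|\gamma|!)^{2-1/j}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\rho'<\rho_2<\rho_1<\rho$. By compactness there is $\sigma\in(1,2)$, with $\sigma\ge2-1/j$, such that $\phi\in G^\sigma$ for $|(y,z)|\le\rho_1$. Extend $\phi$ from this set to a compactly supported function with $C^4$ norm at most $C\ve_2$, where $C$ depends only on $n$. Let $\phi^*$ be a mollification of this extension with a kernel of class $G^\sigma$. Let $\chi\in G^\sigma$ equal $1$ for $|(y,z)|\le\rho_2$ and be supported in $\{|(y,z)|<\rho_1\}$. If the mollification is fine enough and $\ve_2$ is a small multiple of $\ve_1$, Proposition \ref{P:lin} applies to $\phi^*+\chi(\phi-\phi^*)$. Let $v$ be the function that it provides. In $\cO_{\rho_2}$ it is harmonic in $\Om(u)$ and vanishes on $\cF(u)$.

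The quotient $h=v/D$ is smooth up to $\cF(u)$. Extend $D$ and $h$ smoothly from $\Om(u)$ to $\overline{\cO_{\rho_2}}$, with $D<0$ for $x<\phi$. In the rest of this proof $D$ denotes the extension. The functions $\cN D-1$ and $\DH(Dh)$ vanish in $\Om(u)$, and so they vanish to infinite order on $\cF(u)$. Let $b=2-D$. By \eqref{adm}, $b>0$, and $\DH(Db)=2\DH D-2\cN D\le-1$ near $\overline{\Om(u)}$. For small $\ve>0$ put
\[
\Phi^\pm=D+\ve h\pm C_*\ve^2b,\qquad C_*=1+\sup|\cN h| .
\]
Where $\Phi^\pm>0$ we have $D\ge-C\ve$, and so \eqref{expand} gives
\[
\cN\Phi^\pm=1+\ve^2\big(\cN h\pm C_*\DH(Db)\big)+O(\ve^3).
\]
Hence $\cN\Phi^+\le1$ in $\{\Phi^+>0\}$, and $\cN\Phi^-\ge1$ in $\{\Phi^->0\}$. Let $u_\ve$ be the periodic solution in $\cO_{\rho_2}$ with boundary values $\frac12(D+\ve h)_+^2$. By Lemma \ref{L:comp},
\begin{equation}\label{trap}
(\Phi^-)_+\le D_\ve\le(\Phi^+)_+\qquad\text{in }\cO_{\rho_2}.
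\end{equation}

We check that $u_\ve$ is admissible in $\cO_{\rho'}$. On $\cF(u)$ we have $|\nH D|=1$, because $\cN D=1$. Thus at some fixed small scale $u$ satisfies the hypothesis of Proposition \ref{P:smooth}, with $\ve_0/2$ in place of $\ve_0$, around each $q\in\cF(u)$ near $\overline{\cO_{\rho'}}$. The corresponding $\ell$ has gradient $\nH D(q)$. By \eqref{trap}, $u_\ve$ satisfies that hypothesis for all small $\ve$. We apply the proposition near $\cF(u)$ and (L1) away from it. It follows that all derivatives of $D_\ve$ are bounded in $\Om(u_\ve)\cap\overline{\cO_{\rho'}}$, uniformly in $\ve$, and that $X_1D_\ve\ge1/2$ there. So $\Om(u_\ve)=\{x>\phi_\ve\}$, with $\phi_\ve$ bounded in $C^\infty$. By \eqref{trap} and interpolation, $\phi_\ve\to\phi$ in $C^\infty$, and every derivative of $D_\ve-D$ tends to zero uniformly on $\Om(u_\ve)\cap\overline{\cO_{\rho'}}$. The strict inequalities \eqref{adm} therefore hold for $u_\ve$ when $\ve$ is small.

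On $\cF(u_\ve)$, \eqref{trap} gives $|D+\ve h|\le C\ve^2$. Hence
\begin{equation}\label{var}
\phi_\ve=\phi+\ve\dot\phi+O(\ve^2),\qquad\dot\phi=-\frac{h}{X_1D}=-\frac{X_1v}{(X_1D)^2},
\end{equation}
where the right-hand side is evaluated at $x=\phi$. On $\cF(u)$ we have $(X_1D)^{-2}=|\nH(x-\phi)|^2$, which is a positive function of class $G^\sigma$. By the choice of $v$, the function $\dot\phi$ is not of class $G^\sigma$ in the interior of $K$.

Suppose that, for all small $\ve$, the function $\phi_\ve$ satisfies \eqref{wit} for no $\gamma$. Then by \eqref{var} we may apply Lemma \ref{L:approx} with $g=\dot\phi$ and $g_\ve=(\phi_\ve-\phi)/\ve$. It gives $\dot\phi\in G^\sigma$ in the interior of $K$, a contradiction. So there are arbitrarily small $\ve$ for which we can take $\tilde u=u_\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We divide the proof into three steps.

\medskip\noindent\textbf{Step 1. Part (i) in the Heisenberg groups.}
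Let $1=\rho_0>\rho_1>\cdots$ decrease to $3/4$, and let $u_0=\frac12x_+^2$. Suppose that an admissible $u_{j-1}$ in $\cO_{\rho_{j-1}}$ has been constructed. If there is a point near which $\phi_{j-1}$ is not of class $G^\sigma$ for any $\sigma<2$, we are done. Otherwise, Lemma \ref{L:pert} yields an admissible $u_j$ in $\cO_{\rho_j}$ satisfying \eqref{wit} for some $\gamma^j$.

If the process never stops, we make the successive changes so small that $u_j$ converges uniformly and $\phi_j$ converges in $C^\infty$, and that the limit $\phi$ satisfies each of the strict inequalities \eqref{wit}, for $\gamma=\gamma^j$, $j\ge 1$. The limit $u$ vanishes for $x\le\phi$, and $\sqrt{2u}\ge\frac34(x-\phi)_+$ by \eqref{adm}. Thus $u$ is a solution in $\cO_{3/4}$ with $\Om(u)=\{x>\phi\}$. All its free boundary points are regular. By \eqref{wit}, $\phi$ is not of class $G^\sigma$ on $K$ for any $\sigma<2$. Since $K$ is compact, there is a point of $K$ near which $\phi$ is in none of these classes. By the implicit function theorem, the same is true of the hypersurface $\cF(u)$.

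\medskip\noindent\textbf{Step 2. Part (i) in general.}
Let $\G$ be non-Abelian, and let $\lambda\neq0$ be a linear form on $\g_2$. The skew form $\lambda([\cdot,\cdot])$ on $\g_1$ is not zero. After normalizing $\lambda$, we can choose an orthonormal basis of $\g_1$ in which its only non-zero entries above the diagonal are $\lambda([e_{2j-1},e_{2j}])=\lambda_j>0$, for $1\le j\le n$, with $\lambda_1=1$.

Send $e_1,\dots,e_{2n}$ to the fields \eqref{heis}, each $\xi\in\g_2$ to $\lambda(\xi)\pa_t$, and the remaining $e_j$ and the higher layers to zero. This defines a surjective homomorphism $\pi:\G\to\He$. It is linear in exponential coordinates, commutes with the dilations, and satisfies $\DH(u\circ\pi)=(\DH u)\circ\pi$. If $u$ is the solution of Step 1, then $u\circ\pi$ is a solution with free boundary $\pi^{-1}(\cF(u))$. This hypersurface is smooth and non-characteristic, and it has the same Gevrey regularity as $\cF(u)$.

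\medskip\noindent\textbf{Step 3. Part (ii).}
On $\R^{r+2}$, with coordinates $(x,y,z_0,\dots,z_{r-1})$, the fields
\[
X_1=\pa_x,\qquad X_2=\pa_y,\qquad X_3=\sum_{j=0}^{r-1}y^j\pa_{z_j}
\]
define a Carnot group of step $r$, the product of $\R$ with a filiform group. On functions of $x$, $y$ and $t=z_{r-1}$,
\[
\DH=\pa_x^2+\pa_y^2+y^{2r-2}\pa_t^2 .
\]
Let $h(t)=\sum_{k\ge1}e^{-k^{1/r}}\cos kt$. Let $u(x,y,t)$ be the solution in $(-1,1)^2\times\T$ with boundary values $\frac12x_+^2(1+\ve h(t))$. By comparison with $x\pm C\ve$ we have $D\sim_{C\ve}x$. For small $\ve$, Proposition \ref{P:smooth} shows that $\Om(u)=\{x>\phi(y,t)\}$ for $|y|\le1/2$, with $\phi$ smooth. These free boundary points are regular.

Suppose that near each point of the circle $\{y=0\}$ the function $\phi$ is of class $G^\sigma$ for some $\sigma<r$. Then a single $\sigma<r$ works in a strip $|y|\le\delta$. Let $\psi>0$ be the ground state of $-\pa_y^2+y^{2r-2}$ on $\R$, with eigenvalue $\mu^2$. Let $\chi(y)\ge 0$ be a smooth cut-off function, supported in the strip and equal to $1$ near $0$. With $\mu_k=\mu k^{1/r}$, put
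\[
\Theta_k=\chi(y)\,\psi(k^{1/r}y)\,\sinh(\mu_k(1-x))\,e^{-ikt}.
\]
Without the factor $\chi$ this function is harmonic. Since $\psi$ and $\psi'$ are $O(e^{-c|y|^r})$, we have $\DH\Theta_k=O(e^{-ck})$. Now $\Theta_k=0$ for $x=1$, and $u=0$ near $x=-1$. Green's formula therefore gives
\[
\int_{\Om(u)}\Theta_k=\int u\,\DH\Theta_k-\int_{\{x=1\}}u\,\pa_x\Theta_k=(c\,\ve+o(1))\,e^{-k^{1/r}},\qquad c>0 .
\]
On the other hand, integration in $x$ gives
\[
\int_{\Om(u)}\Theta_k=\mu_k^{-1}\iint\chi(y)\,\psi(k^{1/r}y)\cosh\big(\mu_k(1-\phi(y,t))\big)\,e^{-ikt}\,dt\,dy .
\]
The $i$-th derivative of $\xi\mapsto\cosh(\mu_k(1-\xi))$ is at most $i!\,e^{C\mu_k}$ on $[-1,1]$. By composition, the $i$-th derivative in $t$ of $\cosh(\mu_k(1-\phi))$ is at most $e^{C\mu_k}C^{i+1}(i!)^\sigma$. Hence the last integral is $O(e^{Ck^{1/r}-ck^{1/\sigma}})$. Since $\sigma<r$, the two estimates are incompatible for large $k$. There is therefore a regular point near which the free boundary is not of class $G^\sigma$ for any $\sigma<r$.
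\end{proof}

\end{document}
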